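\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Vee}{V_{ee}^{SCE}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\begin{center}
{\LARGE Many-body optimal transport with Coulomb cost:\\[2mm]
the large-$N$ expansion down to order $N^{16/15}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.2in}

\noindent
{\bf Abstract.} We study the optimal cost of the $N$-body optimal transport problem with Coulomb cost in $\R^3$, the SCE functional of density functional theory, at a fixed inhomogeneous marginal. We prove that it equals the mean field energy, of order $N^2$, plus the local density approximation, of order $N^{4/3}$, up to a remainder $O(N^{16/15}(\log N)^{4/5})$. The remainder previously available was $O(N^{7/6})$, for the grand-canonical relaxation. We also show that the remainder can be as large as $cN$. The lower bound holds for each individual configuration, so the same expansion is valid for the ground state energy of the confined Coulomb gas. No crystallization is assumed.

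The gain comes from conformal geometry. Locally, every smooth positive density is the image of a constant one under a map whose shear is of second order. We show that, up to surface terms, the error caused by such a map is quadratic in the shear alone, and hence of fourth order.

\section{Introduction}

{\bf The SCE functional and its large-$N$ limit.}
Let $\rho\ge0$ be a density on $\R^3$ with $\int\rho=N$. The least Coulomb repulsion compatible with $\rho$ is
\be\label{SCE}
 \Vee[\rho]:=\inf_{\gamma_N\mapsto\rho/N}\int_{\R^{3N}}\sum_{1\le i<j\le N}\frac1{|x_i-x_j|}\,d\gamma_N ,
\ee
where $\gamma_N$ runs over the symmetric probability measures on $\R^{3N}$ with one-body marginal $\rho/N$. This is the functional of strictly correlated electrons \cite{Sei99,SGS07}. It is an optimal transport problem with $N$ marginals, and it describes the Hohenberg--Kohn functional in the semiclassical limit \cite{BPG12,CFK13}.

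Cotar, Friesecke and Pass \cite{CFP15} considered $\rho=N\mu$ with a fixed probability density $\mu$. They showed that $\Vee[N\mu]$ is asymptotic to $N^2J[\mu]$, where
$$
 J[\rho]:=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy
$$
is the mean field functional, and they asked for the corrections to this limit.
\\[2mm]
{\bf Previous results.}
By the Lieb--Oxford inequality \cite{LO81} the first correction is at most of order $N^{4/3}$. It was identified by Lewin, Lieb and Seiringer \cite{LLS18} and by Cotar and Petrache \cite{CP19}:
\be\label{twoterm}
 \Vee[N\mu]=N^2J[\mu]+e_*N^{4/3}\int\mu^{4/3}+{\cal R}_N[\mu],\qquad {\cal R}_N[\mu]=o(N^{4/3}).
\ee
Here $e_*<0$ is the energy per volume of the classical uniform electron gas of density one, so the second term is the local density approximation. The constant $e_*$ equals the ground state energy of jellium \cite{CP17,LLS19}. Wigner's conjecture that it is the energy of the body-centred cubic lattice is open, although this lattice is optimal among lattices \cite{MN26}.

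The size of ${\cal R}_N$ measures the accuracy of the local density approximation. For the grand-canonical relaxation of \eqref{SCE}, the estimates of \cite{LLS20} give a remainder $O(N^{7/6})$. For the confined Coulomb gas, the analogue of \eqref{twoterm} is due to Rougerie and Serfaty \cite{RS16}. Armstrong and Serfaty \cite{AS21} obtained an error of essentially surface order at constant density, and Serfaty \cite{Ser23} obtained power-saving errors at variable density by a transport method.
\\[2mm]
{\bf Main results.}
We prove that ${\cal R}_N=O(N^{16/15}(\log N)^{4/5})$, and that no bound of the form $o(N)$ holds in the same class of densities.

The exponents can be understood as follows. In units of the interparticle distance, the density varies on the scale $L=N^{1/3}$. Cutting space into cells of size $\ell$ causes an error $1/\ell$ relative to the term $N^{4/3}$. Within a cell the density varies by $\eta=\ell/L$. Replacing it by a constant causes a relative error $\eta$, and the best choice of $\ell$ gives $N^{7/6}$. Transporting it to a constant and computing the first variation of the energy would leave an error $\eta^2$, which gives $N^{10/9}$. We show that the error is in fact $\eta^4$, which gives $N^{16/15}$.
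\\[2mm]
{\bf Precise statement of main results.}
Our densities may vanish, have unbounded support, or jump to zero across a surface.

\begin{definition}\label{def}
A Borel set $A\subset\R^3$ is \emph{$\kappa$-regular} if, for every ball $B$ of radius $R$ and every $0<t\le R$, the set $\partial A\cap B$ can be covered by $\kappa(R/t)^2$ balls of radius $t$.

A probability density $\mu$ is \emph{admissible} if $\mu=u^3\1_\Omega$, where $\Omega$ is $\kappa$-regular for some $\kappa$, $u\in C^4(\R^3)$, and the function
$$
 U(x):=\max_{0\le k\le4}\ \sup_{|y-x|\le1}|D^ku(y)|
$$
belongs to $L^3(\R^3)\cap L^\infty(\R^3)$.
\end{definition}

Examples are Gaussians, densities with $\mu^{1/3}\in C_c^4(\R^3)$, and restrictions of positive $C^4$ functions to bounded Lipschitz domains.

\begin{theorem}\label{main} (Large-$N$ expansion of the SCE functional)
For every admissible $\mu$ there is a constant $C$ such that, for all $N\ge2$,
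$$
 \Big|\,\Vee[N\mu]-N^2J[\mu]-e_*N^{4/3}\int\mu^{4/3}\,\Big|\le C\,N^{16/15}(\log N)^{4/5}.
$$
\end{theorem}

The lower bound does not need the marginal constraint. A {\it configuration} is a finite set $X=\{x_1,\dots,x_n\}\subset\R^3$, and $|X|=n$. Its energy in a bounded integrable background $\rho\ge0$ is
\be\label{F}
 F(X,\rho):=\sum_{i<j}\frac1{|x_i-x_j|}-\sum_i\int\frac{\rho(y)}{|x_i-y|}\,dy+J[\rho].
\ee

\begin{theorem}\label{pointwise} (Lower bound for every configuration)
For every admissible $\mu$ there is a constant $C$ such that, for all real $N\ge2$ and all configurations $X$,
$$
 F(X,N\mu)\ge e_*N^{4/3}\int\mu^{4/3}-C\,(N+|X|)\,N^{1/15}(\log N)^{4/5}.
$$
\end{theorem}

\begin{corollary}\label{gas} (Ground state energy of the Coulomb gas)
Let $V:\R^3\to\R$ be continuous and have an admissible equilibrium density $\mu$. That is, for some constant $c_V$ the function $\zeta=\mu*|\cdot|^{-1}+V-c_V$ is nonnegative and vanishes $\mu$-a.e. Then
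$$
 \inf_{x_1,\dots,x_N}\Big(\sum_{i<j}\frac1{|x_i-x_j|}+N\sum_iV(x_i)\Big)
 =N^2\Big(J[\mu]+\int V\mu\Big)+e_*N^{4/3}\!\int\mu^{4/3}+O\big(N^{16/15}(\log N)^{4/5}\big).
$$
\end{corollary}

This applies, for instance, if $V\in C^6$ and the equilibrium measure is supported on the closure of a bounded Lipschitz domain, with $\Delta V>0$ on that closure.

\begin{theorem}\label{sharp} (A remainder of order at least $N$)
If $\mu$ is the uniform density on the unit cube, there is $c>0$ such that ${\cal R}_N[\mu]\ge cN$ for all $N\ge2$.
\end{theorem}

Thus the best exponent for admissible densities lies in $[1,16/15]$. We do not determine it.

The proofs of Theorems \ref{main} and \ref{pointwise} rest on two observations. First, a linear variation of the density can be produced by an infinitesimal M\"obius transformation. A cell can therefore be flattened by a map whose stretch is of order $\eta$ but whose shear is only of order $\eta^2$ (Lemma \ref{map}). Second, a stretch merely multiplies the Coulomb kernel by a weight, and the energy is linear in the kernel. Hence the stretch causes no quadratic error, while the error caused by the shear is of the order of its square (Proposition \ref{response}). The second step uses only sharp energy bounds at constant density, and no information about minimizers.

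Several of the tools are due to others. The use of transport maps, and of near-minimality to control the anisotropic part of the first variation, comes from \cite{LS18,Ser23}. Lemma \ref{kernel}(a) is a simple version of the commutator estimates in \cite{Ser23,RoS24}. Localization by averaging goes back to \cite{CLY88,GS95}, decompositions into balls to \cite{FL86,HS02}, and the use of randomly rotated neutral balls for jellium to \cite{LN75}. Conformally deformed lattices appear in the physics literature as planar configurations of variable density \cite{RP96}.
\\[2mm]
{\bf Plan of paper.}
Section \ref{S2} treats constant densities on regular sets. Section \ref{S3} describes how the energy responds to a change of the kernel. Section \ref{S4} constructs the flattening map and proves the results above. The Appendix contains some computations with balls.

\section{The problem at constant density}\label{S2}

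Balls are closed, and $B_R$ is the ball of radius $R$ about the origin. We write $w(z)=1/|z|$ and
$$
 \sigma(R):=R^2\log(2+R).
$$
Until Subsection \ref{S42}, the constants $C,c>0$ depend only on $\kappa$. Balls and cubes are regular with an absolute constant. Complements, intersections of two sets, and bi-Lipschitz maps preserve regularity, with a controlled change of $\kappa$.

\subsection{Random configurations and known results}

A random configuration $X$ has {\it intensity} $\rho$ if $\E|X\cap A|=\int_A\rho$ for all Borel sets $A$. Set
$$
 E[\rho]:=\inf\{\E F(X,\rho)\ :\ X\mbox{ has intensity }\rho\}\ \ge\ -J[\rho].
$$
This is the grand-canonical indirect energy. If $\int\rho=N$ and we also require $|X|=N$ almost surely, the infimum becomes $\Vee[\rho]-J[\rho]$.

Let $X$ be any random configuration with $\E|X|<\infty$, and let $Y$ be independent of $X$ with intensity $\rho'$. The cross terms have mean zero, so
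\be\label{add}
 \E F(X\cup Y,\rho+\rho')=\E F(X,\rho)+\E F(Y,\rho').
\ee
If $Y$ is a Poisson process, the last term vanishes. In particular
\be\label{subadd}
 E[\rho]\le0,\qquad E[\rho+\rho']\le E[\rho]+E[\rho'].
\ee
We also have the scaling relation
\be\label{scaling}
 F(X,\rho)=a\,F\big(aX,\,a^{-3}\rho(\cdot/a)\big),\qquad a>0.
\ee
The following are the only results that we import.

\begin{proposition}\label{known}
\begin{itemize}
\item[(a)] (Thermodynamic limit \cite{LN75,LLS18,CP17,LLS19}) Let $\Lambda_n$ be a cube and $D_n$ the ball about the origin, both of integer volume $n$. Let $g(n)=\inf\{F(X,\1_{D_n}):X\subset D_n,\ |X|=n\}$. Then
$$
 \lim_{n\to\infty}\frac{\Vee[\1_{\Lambda_n}]-J[\1_{\Lambda_n}]}n=\lim_{n\to\infty}\frac{g(n)}n=e_*.
$$
\item[(b)] (Graf--Schenker \cite{GS95}) Divide each cube of the unit lattice into $24$ congruent tetrahedra, and apply a uniformly random rigid motion to this periodic tiling. Let $h_0(|x-y|)$ be the probability that $x$ and $y$ lie in the same tile. Then $(1-h_0(|z|))/|z|$ is bounded and continuous and has a nonnegative Fourier transform.
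\item[(c)] (Di Marino--Lewin--Nenna \cite{DLN25}) There is an absolute constant $C_0$ such that, if $M=\int\rho\ge2$, the infimum $E[\rho]$ is attained by a random configuration with $\big||X|-M\big|\le C_0\sqrt M$ almost surely.
\end{itemize}
\end{proposition}

\subsection{Bounds of surface order}

\begin{lemma}\label{upper}
If $A$ is $\kappa$-regular and lies in a ball of radius $R$, then $E[\1_A]\le e_*|A|+C\sigma(R)$.
\end{lemma}

\begin{proof}
We begin with cubes. Dilate the random tiling of Proposition \ref{known}(b) by a factor $s$. The part of the Coulomb kernel removed by the tiling is positive definite and at most $C/s$ at the origin. So for every $X$,
$$
 F(X,\1_{\Lambda_n})\ge\E\sum_{\text{tiles }\Delta}F(X\cap\Delta,\1_{\Lambda_n\cap\Delta})-C|X|/s .
$$
Average this over an almost optimal plan for $\Vee[\1_{\Lambda_n}]$. Each tile inside $\Lambda_n$ contributes at least $E[\1_\Delta]$, which is the same for all tiles. Each of the $O(n^{2/3})$ tiles meeting $\partial\Lambda_n$ contributes at least $-J[\1_\Delta]$. Dividing by $n$ and letting $n\to\infty$ gives $E[\1_\Delta]\le e_*|\Delta|+Cs^2$. By \eqref{subadd}, $E[\1_Q]\le e_*|Q|+Cs^2$ for every cube $Q$ of side $s$.

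For $R<1$ the lemma follows from $E\le0$. For $R\ge1$, consider the maximal dyadic cubes of side at least one contained in $A$. The parent of each meets $\partial A$, so at most $C(R/t)^2$ of them have side $t$. There are at most $C\log(2+R)$ possible sides. The rest of $A$ lies in unit cubes meeting $\partial A$ and has volume at most $CR^2$. Now apply \eqref{subadd}.
\end{proof}

The matching lower bound holds for all configurations, neutral or not.

\begin{lemma}\label{lower}
Let $B$ be a ball of radius $R>0$ and $X\subset B$ a configuration.
\begin{itemize}
\item[(a)] If $A\subset B$ is $\kappa$-regular, then $F(X,\1_A)\ge e_*|A|-C\sigma(R)$.
\item[(b)] If $0\le\rho\le\1_B$, then $F(X,\rho)\ge-C(R^3+\sigma(R))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R_v$ denote the radius of a ball of volume $v$.

{\it Step 1: neutralization.} Let $m\ge1$ be an integer, $X\subset D_m$ and $n=|X|$. Suppose $n\le m$, and add $q=m-n$ independent uniform points of $\partial D_m$. By Newton's theorem the mean energy changes by $-q^2/R_m+q(q-1)/(2R_m)\le0$. Hence $F(X,\1_{D_m})\ge g(m)$.

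Suppose $n>m$, and enlarge the background to $D_n$. Newton's theorem gives
$$
 F(X,\1_{D_m})=F(X,\1_{D_n})+\int_m^n\frac{n-v}{R_v}\,dv\ge g(n)+\frac{(n-m)^2}{2R_n},
$$
and therefore
$$
 F(X,\1_{D_m})-e_*m\ge\big(g(n)-e_*n\big)-e_*^2R_n+\frac{(n-m)^2}{4R_n}.
$$
For $n\ge2m$ the right hand side is at least $cn^{5/3}-Cn\ge-C$. So in all cases
\be\label{neutral}
 F(X,\1_{D_m})\ge e_*m-\max_{m\le n\le2m}\big(e_*n-g(n)\big)_+-CR_m .
\ee
By Proposition \ref{known}(a) this is $e_*m+o(m)$, uniformly in $X\subset D_m$.

{\it Step 2: neutral balls.} Fix $X\subset D_n$ with $|X|=n$. Place $k$ disjoint cubes of side $3R_n$ in $D_m$, with $27R_n^3k=m+o(m)$ as $m\to\infty$. At the centre of each cube put a copy of $D_n$ and $X$, rotated independently and uniformly. The mean charge of each copy is radial and neutral, so different copies have zero mean interaction. Fill the rest of each cube independently using Lemma \ref{upper}, and fill the rest of $D_m$ with a Poisson process. By \eqref{add} and Step 1,
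$$
 e_*m+o(m)\le k\big(F(X,\1_{D_n})+e_*(27R_n^3-n)+C\sigma(R_n)\big).
$$
Letting $m\to\infty$ gives $g(n)\ge e_*n-C\sigma(R_n)$. By \eqref{neutral}, $F(X,\1_{D_m})\ge e_*m-C\sigma(R_m)$ for all $m$ and all $X\subset D_m$.

{\it Step 3: general sets.} If $R\ge1$, we may assume $B\subset D_m$ with $m\le|B|+1$. Filling $D_m\setminus A$ by Lemma \ref{upper} and using \eqref{add} proves (a). If $R<1$ and $n=|X|$, then
$$
 F(X,\1_A)\ge\frac{n(n-1)}{4R}-2\pi R^2n\ge-CR^2 ,
$$
which also proves (a). For (b), add a Poisson process of intensity $\1_B-\rho$ and use (a) with $A=B$.
\end{proof}

\section{Response of the energy to a change of the kernel}\label{S3}

Throughout this section $\ell\ge1$, the set $A\subset B_\ell$ is $\kappa$-regular, and $X\subset B_\ell$ is a configuration with $n$ points. Let $\nu=\sum_i\delta_{x_i}-\1_A$. For a symmetric kernel $k$ put
$$
 \av k:=\frac12\iint_{x\ne y}k(x,y)\,d\nu(x)\,d\nu(y),
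$$
so that $\av w=F(X,\1_A)$. We define the {\it excess energy} by
\be\label{excess}
 \Xi:=F(X,\1_A)-e_*|A|+C_1\sigma(\ell).
\ee
By Lemma \ref{lower} we can fix $C_1=C_1(\kappa)$ so that $\Xi\ge\sigma(\ell)$ always holds.

For two points $x\neq y$ we write
$$
 r=|x-y|,\qquad\omega=(x-y)/r,\qquad\bar x=(x+y)/2 .
$$
Kernels will be defined for $x\ne y$ in $B_{2\ell}$, with two continuous derivatives in each variable. For $\gamma\in\{0,1\}$ we set
$$
 \|k\|_\gamma:=\max_{|\alpha|,|\beta|\le2}\ \sup_{x\ne y\in B_{2\ell}}(\ell/r)^\gamma\,r^{1+|\alpha|+|\beta|}\,|\partial_x^\alpha\partial_y^\beta k(x,y)| .
$$
Thus $\gamma=0$ allows a Coulomb singularity, while $\gamma=1$ requires $k$ to be of size $1/\ell$.

\subsection{Localization and kernel estimates}

For $s>0$ consider the following measure on balls $B$ with centre $c_B$ and diameter $D$:
$$
 d\pi_s(B):=\frac{12}{\pi s^2D^2}\,\1_{\{0<D<s\}}\,dc_B\,dD .
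$$
Let $y_s(r)=(1-e^{-r/s})/r$. Its Fourier transform is $\hat y_s(\xi)=4\pi|\xi|^{-2}(1+s^2|\xi|^2)^{-1}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{balls}
\begin{itemize}
\item[(a)] $\int\1_B(x)\1_B(y)\,d\pi_s(B)=(1-r/s)_+^3$.
\item[(b)] The kernel $v_s(r)=\big(1-(1-r/s)_+^3\big)/r$ satisfies $v_s(0)=3/s$ and $\hat v_s\ge c\,\hat y_s$.
\item[(c)] Let $s=5\ell$. For a polynomial $p$ of degree at most three put $p^\sharp=p-\frac{s^2}{80}\Delta p$. Then $\int p^\sharp(c_B)\1_B(x)\,d\pi_s(B)=p(x)$, and
$$
 \Big\|\,\frac1r\Big(\int p^\sharp(c_B)\1_B(x)\1_B(y)\,d\pi_s(B)-p(\bar x)\Big)\Big\|_1\le C\sup_{B_\ell}|p| .
$$
\end{itemize}
\end{lemma}

By (a) and (b), for any configuration and any bounded integrable background,
\be\label{localize}
 F(X,\rho)\ge\int F(X\cap B,\rho\1_B)\,d\pi_s(B)+c\,W_s-\frac{3|X|}{2s}.
\ee
Here $W_s\ge0$ is the double integral of $y_s$ against $\sum_i\delta_{x_i}-\rho$, diagonal included. In the rest of this section $\rho=\1_A$.

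\begin{lemma}\label{apriori}
Let $P=\sum_{i<j}e^{-|x_i-x_j|}/|x_i-x_j|$. Then
\begin{align}
 P+\tfrac12W_1&\le F(X,\1_A)+14n,\qquad n\le C(\Xi+\ell^3),\label{ap1}\\
 W_t&\le C\big(\Xi+t^{-1}\ell^3\log(2+\ell)\big)\qquad\mbox{for }1\le t\le8\ell.\label{ap2}
\end{align}
\end{lemma}

\begin{proof}
Write $w=e^{-r}/r+y_1$. We have $\av{e^{-r}/r}\ge P-4\pi n$ and $\av{y_1}=(W_1-n)/2$, which gives the first inequality.

Cover $B_\ell$ by $C\ell^3$ unit cubes and count the pairs within each cube. This gives $P\ge cn^2/\ell^3-Cn$. Since $F(X,\1_A)\le\Xi$, it follows that $cn^2/\ell^3\le\Xi+Cn$, and hence $n\le C(\Xi+\ell^3)$.

For \eqref{ap2} use \eqref{localize} with $s=t$. Balls which miss $A$ have nonnegative energy. To the others we apply Lemma \ref{lower}(a). Their centres lie in $B_{5\ell}$, so
\be\label{sumballs}
 \int_{B\cap A\ne\emptyset}\sigma(D)\,d\pi_t(B)\le C\,t^{-1}\ell^3\log(2+\ell).
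\ee
Since $\int|A\cap B|\,d\pi_t=|A|$, inequality \eqref{ap2} follows from the bound on $n$.
\end{proof}

Inequality \eqref{ap2} says that a configuration of small excess has little energy at long wavelengths. This is why kernels without a Coulomb singularity contribute only at surface order, up to logarithms.

\begin{lemma}\label{kernel}
\begin{itemize}
\item[(a)] $|\av k|\le C\|k\|_0\big(F(X,\1_A)+15n+|A|\big)\le C\|k\|_0(\Xi+\ell^3)$.
\item[(b)] $|\av k|\le C\|k\|_1\big(\Xi+\ell^2\log^2(2+\ell)\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|k\|_\gamma=1$. Multiply $k$ by $\chi(x/\ell)\chi(y/\ell)$, where $\chi$ is a fixed smooth function equal to one on $B_1$ and supported in the interior of $B_2$. This leaves $\av k$ unchanged and increases the norm by at most a constant factor. By a smooth dyadic partition of unity in $r$, write $k=k_*+\sum_tk_t$. Here $k_*$ is supported in $r\le2$, the index $t$ runs over the powers of two in $[2,8\ell]$, and $k_t$ is supported in $t/2\le r\le2t$.

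Since $|k_*|\le C\ell^{-\gamma}e^{-r}/r$,
\be\label{short}
 |\av{k_*}|\le C\ell^{-\gamma}(P+n+|A|).
\ee
For the other terms let $\phi_t=(1-t^2\Delta)^{-1}\nu$, which belongs to $L^2(\R^3)$. As $k_t$ vanishes near the diagonal,
$$
 \av{k_t}=\frac12\iint\big[(1-t^2\Delta_x)(1-t^2\Delta_y)k_t\big](x,y)\,\phi_t(x)\phi_t(y)\,dx\,dy .
$$
The bracket is bounded by $Ct^{-1}(t/\ell)^\gamma\1_{\{r\le2t\}}$. Young's convolution inequality and Plancherel's formula give
\be\label{long}
 |\av{k_t}|\le C(t/\ell)^\gamma G_t,\qquad G_t:=\int\frac{t^2\,|\hat\nu(\xi)|^2}{(1+t^2|\xi|^2)^2}\,d\xi .
\ee
The multiplier in $G_t$ is at most $\hat y_t$, and its sum over dyadic $t\ge2$ is at most $C\hat y_1$. Hence $G_t\le CW_t$ and $\sum_tG_t\le CW_1$.

For $\gamma=0$, part (a) now follows from \eqref{short}, \eqref{long} and \eqref{ap1}. For $\gamma=1$ we use \eqref{ap2} to get
$$
 |\av k|\le\frac C\ell(\Xi+\ell^3)+C\sum_t\frac t\ell\Big(\Xi+\frac{\ell^3\log(2+\ell)}t\Big),
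$$
which proves (b).
\end{proof}

\subsection{Stretch and shear}

We come to the central estimate. In the application, $f$ describes an isotropic stretch and $S$ a shear. The point is that the volume term on the right of \eqref{resp} involves only $S$.

\begin{proposition}\label{response}
There is $c_0=c_0(\kappa)>0$ with the following property. Let $f$ and $S$ be polynomials on $\R^3$ of degree at most three, with values in $\R$ and in the traceless symmetric matrices respectively. Suppose that $|f|\le\alpha$ and $|S|\le\beta$ on $B_\ell$, where $\alpha+\beta\le c_0$. Then the kernel
$$
 k_{f,S}(x,y):=\frac{f(\bar x)+\omega\cdot S(\bar x)\omega}r
$$
satisfies
\be\label{resp}
 \Big|\av{k_{f,S}}-e_*\int_Af\Big|\le\frac14\Xi+C\beta^2\ell^3+C(\alpha+\beta)\ell^2\log^2(2+\ell).
\ee
\end{proposition}

\begin{proof}
We approximate $w+k_{f,S}$ by a positive superposition of affinely deformed Coulomb kernels on balls. Let $s=5\ell$. Only balls meeting $B_\ell$ matter, and their centres lie in $B_{4\ell}$. There we have $|f^\sharp|\le C\alpha$ and $|S^\sharp|\le C\beta$. For such a ball put
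$$
 \theta_B=1+f^\sharp(c_B),\qquad M_B=\exp\big(-S^\sharp(c_B)/\theta_B\big).
$$
If $\alpha+\beta$ is small, then $\frac12\le\theta_B\le2$ and $|M_B^{\pm1}|\le2$. Since $S^\sharp$ is traceless, $\det M_B=1$. By Taylor expansion,
\be\label{affine}
 \frac{\theta_B}{|M_B(x-y)|}=\frac{1+f^\sharp(c_B)+\omega\cdot S^\sharp(c_B)\omega}r+q_B(x,y),\qquad\|q_B\|_0\le C\beta^2 .
\ee
Let $\av\cdot_B$ denote $\av\cdot$ formed with $X\cap B$ and $A\cap B$. We apply $\av\cdot_B$ to \eqref{affine}, integrate against $\pi_s$, and consider the three terms in turn.

{\it The left hand side.} As $M_B$ preserves volume,
$$
 \big\langle|M_B(x-y)|^{-1}\big\rangle_B=F\big(M_B(X\cap B),\1_{M_B(A\cap B)}\big).
$$
This is nonnegative if $A\cap B=\emptyset$. In any case it is at least $e_*|A\cap B|-C\sigma(D)$, by Lemma \ref{lower}(a). By Lemma \ref{balls}(c) and \eqref{sumballs}, the integral of the left hand side is at least
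$$
 e_*\int_A(1+f)-C\sigma(\ell).
$$

{\it The first term on the right.} By Lemma \ref{balls}(a) and (c), its integral equals
$$
 \av w-\av{v_s}+\av{k_{f,S}}+\av{k'},\qquad\|k'\|_1\le C(\alpha+\beta).
$$
Here $\av w\le e_*|A|+\Xi$. Also $-\av{v_s}\le3n/(2s)\le C\Xi$, by Lemma \ref{balls}(b) and \eqref{ap1}. The term $\av{k'}$ is bounded by Lemma \ref{kernel}(b).

{\it The remainder.} Apply the first inequality of Lemma \ref{kernel}(a) to $X\cap B$ and $A\cap B$, and then use \eqref{localize}:
$$
 \int|\av{q_B}_B|\,d\pi_s\le C\beta^2\int\big(F(X\cap B,\1_{A\cap B})+15|X\cap B|+|A\cap B|\big)\,d\pi_s\le C\beta^2(\Xi+\ell^3).
$$

Combining the three estimates, we find a constant $C_2$ such that, for small $\alpha+\beta$,
$$
 \av{k_{f,S}}-e_*\int_Af\ge-C_2\Xi-C\beta^2\ell^3-C(\alpha+\beta)\ell^2\log^2(2+\ell).
$$
The left hand side is linear in $(f,S)$. If $c_0$ is small enough, we may apply this inequality to $\pm4C_2(f,S)$. Dividing by $4C_2$ gives \eqref{resp}.
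\end{proof}

\section{The problem at variable density}\label{S4}

\subsection{An almost conformal flattening map}

\begin{lemma}\label{map}
Let $\eta>0$ be sufficiently small. Let $\rho\in C^4(B_8)$ satisfy $\rho(0)=1$ and $|D^k\rho|\le\eta^k$ for $1\le k\le4$. Then there is a map $\Phi:B_4\to B_8$ with
$$
 \|\Phi-{\rm id}\|_{C^2}\le C\eta,\qquad\rho(\Phi)\det D\Phi=1,
$$
and there are polynomials $f,S$ of the type in Proposition \ref{response}, such that on $B_4$
$$
 |f|\le C\eta,\qquad|S|\le C\eta^2,\qquad|\rho(\Phi)^{1/3}-1-f|\le C\eta^4
$$
and
\be\label{kerexp}
 \frac1{|\Phi(x)-\Phi(y)|}=\frac1r+k_{f,S}+k'+k'',\qquad\|k'\|_1\le C\eta^2,\quad\|k''\|_0\le C\eta^4 .
\ee
The norms are taken with $\ell=2$.
\end{lemma}

\begin{proof}
{\it Construction of the map.} By Taylor's theorem,
$$
 \rho=1+\eta p_1+\eta^2p_2+\eta^3p_3+O(\eta^4)\quad\mbox{in }C^2(B_8),
$$
where $p_k$ is a homogeneous polynomial of degree $k$ with bounded coefficients. We first look for an approximate solution
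$$
 \Phi_0={\rm id}+\eta\Psi_1+\eta^2\Psi_2+\eta^3\Psi_3,
$$
with $\Psi_k$ a homogeneous polynomial vector field of degree $k+1$. Expand $\big(1+\sum_k\eta^kp_k(\Phi_0)\big)\det D\Phi_0$ in powers of $\eta$, keeping the $p_k$ fixed. For $k\le3$ the coefficient of $\eta^k$ is ${\rm div}\,\Psi_k+g_k$. Here $g_k$ is homogeneous of degree $k$ and depends only on the $p_j$ and on $\Psi_1,\dots,\Psi_{k-1}$. In particular $g_1=p_1$. Write $p_1(x)=-3b\cdot x$ and choose
$$
 \Psi_1(x)=(b\cdot x)\,x-\tfrac12|x|^2b,\qquad\Psi_k(x)=-\frac{g_k(x)}{k+3}\,x\quad(k=2,3).
$$
Then all three coefficients vanish, so $\tau:=\rho(\Phi_0)\det D\Phi_0=1+O(\eta^4)$ in $C^2(B_6)$. The field $\Psi_1$ generates a M\"obius transformation:
\be\label{killing}
 D\Psi_1(x)=(b\cdot x)I+(x\otimes b-b\otimes x).
\ee

To correct the Jacobian, let $T(x)=\big(\int_0^{x_1}\tau(t,x_2,x_3)\,dt,\ x_2,\ x_3\big)$. Then $\det DT=\tau$ and $T={\rm id}+O(\eta^4)$ in $C^2(B_6)$. Hence $\Phi:=\Phi_0\circ T^{-1}$ is defined on $B_4$, satisfies $\rho(\Phi)\det D\Phi=1$, and equals $\Phi_0+O(\eta^4)$ in $C^2(B_4)$.

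{\it Expansion of the kernel.} Put $\delta=\Phi-\Phi_0$ and $\Phi_\lambda=\Phi_0+\lambda\delta$. The kernels belonging to $\Phi$ and $\Phi_0$ differ by
$$
 \int_0^1\nabla w\big(\Phi_\lambda(x)-\Phi_\lambda(y)\big)\cdot\big(\delta(x)-\delta(y)\big)\,d\lambda .
$$
This has norm $\|\cdot\|_0\le C\eta^4$, because $|\Phi_\lambda(x)-\Phi_\lambda(y)|\ge r/2$, $|\delta(x)-\delta(y)|\le C\eta^4r$, and the norm involves only two derivatives in each variable.

Since $\Phi_0$ has degree at most four,
$$
 \Phi_0(x)-\Phi_0(y)=r\Big(D\Phi_0(\bar x)\omega+\frac{r^2}{24}D^3\Phi_0(\bar x)(\omega,\omega,\omega)\Big).
$$
The polynomial $D^3\Phi_0$ is $O(\eta^2)$. Dropping it therefore changes the kernel by a term $k'$ with $\|k'\|_1\le C\eta^2$.

Finally write $D\Phi_0^TD\Phi_0=j^2\exp(2\Gamma)$, where $j=(\det D\Phi_0)^{1/3}$ and $\Gamma$ is symmetric and traceless. Both $j$ and $\Gamma$ are analytic functions of $\eta\bar x$. The second term in \eqref{killing} is antisymmetric, so $\Gamma=O(\eta^2)$. Consequently
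$$
 \frac1{|D\Phi_0(\bar x)\omega|}=\frac1j-\frac{\omega\cdot\Gamma\omega}j+O(\eta^4).
$$
Let $f$ and $S$ be the cubic Taylor polynomials at the origin of $1/j-1$ and $-\Gamma/j$. Then $S$ is traceless, $f=O(\eta)$ and $S=O(\eta^2)$. The last display equals $1+f(\bar x)+\omega\cdot S(\bar x)\omega$ up to an error which is $O(\eta^4)$ together with its derivatives in $(\bar x,\omega)$. This proves \eqref{kerexp}. Moreover $\rho(\Phi)^{1/3}=(\det D\Phi)^{-1/3}=1+f+O(\eta^4)$.
\end{proof}

\begin{proposition}\label{cell} (Local density approximation in a cell)
There is $\eta_0=\eta_0(\kappa)\in(0,1]$ with the following property. Let $\ell>0$ and $0<\eta\le\eta_0$. Let $\rho\in C^4(B_{8\ell})$ satisfy $\rho(0)=1$ and $\ell^k|D^k\rho|\le\eta^k$ for $1\le k\le4$. Then for every $\kappa$-regular $A\subset B_\ell$ and every configuration $X\subset B_\ell$,
\begin{align*}
 F(X,\rho\1_A)&\ge e_*\int_A\rho^{4/3}-C\big(\sigma(\ell)+\eta^4\ell^3\big),\\
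 E[\rho\1_A]&\le e_*\int_A\rho^{4/3}+C\big(\sigma(\ell)+\eta^4\ell^3\big).
\end{align*}
\end{proposition}

\begin{proof}
For $\ell\le1$ this follows from Lemma \ref{lower}(b), \eqref{scaling} and $E\le0$.

Let $\ell\ge1$. Apply Lemma \ref{map} to $\rho(\ell\,\cdot)$ and scale back, obtaining a map $\Phi$ on $B_{4\ell}$. The sets $A'=\Phi^{-1}(A)$ and $X'=\Phi^{-1}(X)$ lie in $B_{2\ell}$, and $A'$ is $C\kappa$-regular. We use Section \ref{S3} for $X'$ and $A'$, with $2\ell$ in place of $\ell$. The bounds on the norms in \eqref{kerexp} are unchanged by the scaling.

As $\Phi$ transports $\1_{A'}$ to $\rho\1_A$,
$$
 F(X,\rho\1_A)=F(X',\1_{A'})+\av{k_{f,S}}+\av{k'}+\av{k''},\qquad
 \int_A\rho^{4/3}=\int_{A'}(1+f)+O(\eta^4\ell^3).
$$
Apply Proposition \ref{response} with $\alpha=C\eta$ and $\beta=C\eta^2$, and apply Lemma \ref{kernel} to $k'$ and $k''$. For small $\eta_0$ we obtain
$$
 \Big|\Big(F(X,\rho\1_A)-e_*\int_A\rho^{4/3}\Big)-\big(F(X',\1_{A'})-e_*|A'|\big)\Big|
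 \le\frac12\Xi+C\eta^4\ell^3+C\eta\,\ell^2\log^2(2+\ell).
$$
By Young's inequality,
$$
 \eta\,\ell^2\log^2(2+\ell)\le\eta^4\ell^3+\ell^{5/3}\log^{8/3}(2+\ell)\le\eta^4\ell^3+C\sigma(\ell).
$$
In view of \eqref{excess}, we have shown that
$$
 \tfrac12\Xi-C\big(\sigma(\ell)+\eta^4\ell^3\big)\le F(X,\rho\1_A)-e_*\int_A\rho^{4/3}\le\tfrac32\Xi+C\big(\sigma(\ell)+\eta^4\ell^3\big).
$$
The first claim follows from $\Xi\ge0$. For the second, Lemma \ref{upper} provides a random $X'$ of intensity $\1_{A'}$ with $\E\,\Xi\le C\sigma(\ell)$, and $\Phi(X')$ has intensity $\rho\1_A$.
\end{proof}

\subsection{Proofs of the main results}\label{S42}

Let $\mu=u^3\1_\Omega$ be admissible. Constants may now depend on $\mu$. For real $N\ge2$ put
$$
 s=\tfrac1{30}N^{-1/15}(\log N)^{1/5}\le\tfrac1{20},\qquad\varepsilon_N=N^{16/15}(\log N)^{4/5}.
$$
This choice balances the two errors below:
\be\label{balance}
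 s^{-1}N\log N+s^4N^{4/3}\le C\varepsilon_N .
\ee

Let $B$ be a ball with centre $z$ and radius $R\le s$, and let $Q$ be either $B$ or a cube in $B$. Put
$$
 U_z=\max_{0\le k\le4}\ \sup_{|y-z|\le8s}|D^ku(y)|,\qquad d(z,R)=U_z^3R^2N\log N+U_z^4R^7N^{4/3}.
$$
Note that $U_z\le U(x)$ whenever $|x-z|\le s$. We claim that, for all $X\subset B$,
\be\label{local}
 F(X,N\mu\1_Q)\ge e_*\int_Q(N\mu)^{4/3}-C\,d(z,R),\qquad
 E[N\mu\1_Q]\le e_*\int_Q(N\mu)^{4/3}+C\,d(z,R).
\ee
We may assume $U_z>0$. Let $C_3\ge8$ be a large absolute constant.

Suppose first that $C_3RU_z\le\eta_0u(z)$, and put $\eta=C_3RU_z/u(z)$. Within distance $8R$ of $z$ we have $|u|\le2u(z)$. Since $u(z)\le U_z$, the product rule gives $R^k|D^k(u^3)|\le\eta^ku(z)^3$ there, for $1\le k\le4$. Rescale by \eqref{scaling} with $a=N^{1/3}u(z)$ and apply Proposition \ref{cell} with $\ell=aR$. The error is
$$
 Ca\big(\sigma(aR)+\eta^4(aR)^3\big)\le C\,d(z,R).
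$$
In the remaining case $N\mu\le a^3$ on $B$, with $a=CN^{1/3}RU_z$. Then Lemma \ref{lower}(b), \eqref{scaling} and $E\le0$ give \eqref{local}, because $a\big((aR)^3+\sigma(aR)\big)\le C\,d(z,R)$. This proves the claim.
\\[2mm]
{\bf Proof of Theorem \ref{pointwise}.}
Apply \eqref{localize} with $\rho=N\mu$, and then the first inequality in \eqref{local} to each ball. The main terms integrate to $e_*\int(N\mu)^{4/3}$. By \eqref{balance},
$$
 \int d(c_B,D/2)\,d\pi_s(B)\le Cs^{-1}N\log N\int U^3+Cs^4N^{4/3}\int U^4\le C\varepsilon_N .
$$
Finally, $3|X|/(2s)\le C|X|\varepsilon_N/N$. \qed
\\[2mm]
{\bf Proof of Theorem \ref{main}.}
Write $I=\int\mu^{4/3}$. The lower bound follows by integrating Theorem \ref{pointwise} against a transport plan.

For the upper bound, divide $\R^3$ into cubes of side $s$. Apply the second inequality in \eqref{local} to finitely many of them, use \eqref{subadd}, and let the finite family exhaust $\R^3$. The errors sum to at most $C\varepsilon_N$ as before. Thus, for all real $N\ge2$,
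\be\label{GC}
 E[N\mu]\le e_*N^{4/3}I+C\varepsilon_N .
\ee

It remains to fix the particle number. We may assume that $N$ is a large integer, since the product plan gives $\Vee[N\mu]\le N^2J[\mu]$. Put $M=N-C_0\sqrt N$, and let $X$ be the minimizer for $E[M\mu]$ from Proposition \ref{known}(c). Both $n=|X|$ and $n'=2M-n$ lie in $[N-2C_0\sqrt N,N]$. Given $X$, add a set $Y$ of $N-n$ independent points with law $\mu$. Then $X\cup Y$ has exactly $N$ points and intensity $N\mu$.

Conditionally on $X$, the mean of $F(Y,(N-n)\mu)$ is $-(N-n)J[\mu]\le0$. Applying \eqref{add} conditionally gives
$$
 \Vee[N\mu]-N^2J[\mu]\le\E F(X\cup Y,N\mu)\le\E F(X,n\mu).
$$
Since $t\mapsto F(X,t\mu)$ is a quadratic polynomial,
$$
 F(X,n\mu)=2F(X,M\mu)-F(X,n'\mu)+2(n-M)^2J[\mu].
$$
We bound the mean of the first term by \eqref{GC}, and the second term by Theorem \ref{pointwise}. The third term is $O(N)$. As $M^{4/3}$ and $(n')^{4/3}$ both equal $N^{4/3}+O(N^{5/6})$, we conclude that $\E F(X,n\mu)\le e_*N^{4/3}I+C\varepsilon_N$. \qed
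\\[2mm]
{\bf Proof of Corollary \ref{gas}.}
Integrating $\zeta$ against $\mu$ gives $c_V=2J[\mu]+\int V\mu$. The energy of an $N$-point configuration $X$ therefore equals
$$
 N^2\Big(J[\mu]+\int V\mu\Big)+F(X,N\mu)+N\sum_i\zeta(x_i).
$$
The lower bound follows from Theorem \ref{pointwise} and $\zeta\ge0$. For the upper bound, average over an almost optimal plan with marginal $\mu$ and use Theorem \ref{main}. \qed
\\[2mm]
{\bf Proof of Theorem \ref{sharp}.}
Let $Q$ be a cube of volume $N$ and ${\cal E}=\Vee[\1_Q]-J[\1_Q]$. By \eqref{scaling}, ${\cal R}_N[\mu]=N^{1/3}({\cal E}-e_*N)$.

Take a plan for $\1_Q$ whose mean energy \eqref{F} is ${\cal E}'<\infty$. Build a cube $\Lambda$ from $k^3$ translates of $Q$, and put an independent sample of the plan in each. Their union $Z$ satisfies $\E F(Z,\1_\Lambda)=k^3{\cal E}'$ by \eqref{add}. Let $p$ be the number of pairs in $Z$ at distance at most $1/6$. By independence, two cubes $Q',Q''$ with a common face contribute
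$$
 \int_{Q'}\int_{Q''}\1_{\{|x-y|\le1/6\}}\,dx\,dy\ge cN^{2/3}
$$
to $\E p$. Hence $\E p\ge ck^3N^{2/3}$ for $k\ge2$.

Now move each point that belongs to such a pair by an independent uniform unit vector, and call the result $Z'$. By Newton's theorem no pair energy increases in the mean, and each of the $p$ close pairs goes from at least $6$ to at most $1$. At most $2p$ points are moved. Each loses at most $\int_{|z|<1}(|z|^{-1}-1)\,dz=2\pi/3$ of its attraction to the background. Together with Lemma \ref{lower}(a), this gives
$$
 e_*k^3N-o(k^3)\le\E F(Z',\1_\Lambda)\le k^3{\cal E}'-\Big(5-\frac{4\pi}3\Big)\E p .
$$
Since $5>4\pi/3$, letting $k\to\infty$ and then ${\cal E}'\to{\cal E}$ yields ${\cal E}\ge e_*N+cN^{2/3}$. \qed

\section{Appendix}

{\bf Proof of Lemma \ref{balls}.}
The centres of the balls of diameter $D$ containing both $x$ and $y$ form a lens, which is empty if $D<r$. Use coordinates $(t,z)\in\R\times\R^2$ about $\bar x$, with $t$ along $\omega$. The lens is then
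\be\label{lens}
 \big\{|z|^2+(|t|+r/2)^2\le D^2/4\big\},
\ee
and its volume is $\frac\pi{12}(2D^3-3D^2r+r^3)$. For $r\le s$,
$$
 \frac1{s^2}\int_r^s\frac{2D^3-3D^2r+r^3}{D^2}\,dD=(1-r/s)^3,
$$
which proves (a).

For (b), the formula for the Fourier transform of a radial function and one integration by parts give, with $q=s|\xi|$,
$$
 \hat v_s(\xi)=\frac{4\pi}{|\xi|^2}\int_0^13(1-t)^2\cos(qt)\,dt=\frac{4\pi}{|\xi|^2}\cdot\frac{6(q-\sin q)}{q^3}.
$$
The last factor is positive, tends to $1$ as $q\to0$, and is asymptotic to $6/q^2$ as $q\to\infty$. It is therefore at least $c/(1+q^2)$.

For (c), expand $p^\sharp$ about $\bar x$. The lens is symmetric about $\bar x$, so the linear and cubic terms integrate to zero. By \eqref{lens}, the integrals of $t^2$ and of $|z|^2$ over the lens are homogeneous polynomials of degree five in $(D,r)$. For $x,y\in B_{2\ell}$ we have $\lambda:=r/s\le4/5$, and integration in $D$ yields
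$$
 \int p^\sharp(c_B)\1_B(x)\1_B(y)\,d\pi_s
 =(1-\lambda)^3p^\sharp(\bar x)+s^2a_1(\lambda)\,\Delta p^\sharp(\bar x)+s^2a_2(\lambda)\,\omega\cdot D^2p^\sharp(\bar x)\omega .
$$
Here each $a_i$ is a fixed polynomial plus a multiple of $\lambda^4\log\lambda$.

At $r=0$ the lens is a ball of diameter $D$, on which the mean of $p^\sharp$ is $p^\sharp+D^2\Delta p^\sharp/40$. The diameter has weight $2D\,dD/s^2$. Hence $a_1(0)=1/80$ and $a_2(0)=0$. Since $\Delta^2p=0$, the value at $r=0$ is $p(\bar x)$, which is the first assertion.

Each of the functions $\psi=(1-\lambda)^3-1$, $a_1-a_1(0)$ and $a_2$ satisfies $|\lambda^j\psi^{(j)}(\lambda)|\le C\lambda$ for $j\le4$. Derivatives of order $j$ of $\omega$ are $O(r^{-j})$, and those of $p$ on $B_{2\ell}$ are at most $C\ell^{-j}\sup_{B_\ell}|p|$. The second assertion follows by the product rule. \qed

\section{Conclusions}

For strictly correlated electrons with a piecewise smooth density of the type in Definition \ref{def}, varying on a scale of $L$ interparticle distances, the local density approximation has relative error at most $C(L^{-1}\log L)^{4/5}$. The same holds for the ground state of the Coulomb gas. The reason is that the Coulomb cost is homogeneous and isotropic, so that to first order a density gradient can be absorbed by a conformal change of variables. A relative error of order $L^{-1}$ cannot be avoided in general. Whether the exponent $4/5$ can be raised to $1$ remains open.

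\end{document}
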